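\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[equation]{Claim}

\newcommand{\nP}{\mathbb{P}}
\newcommand{\nA}{\mathbb{A}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sX}{\mathscr{X}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
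\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Generic linkage and cycles with rational singularities]{Generic linkage and algebraic cycles with rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral Chow group of codimension $c$ cycles on a nonsingular projective $n$-fold in characteristic zero is generated by subvarieties with rational singularities as soon as $c\geq (2n)^{2/3}$. The same is true in the middle dimension for every $n$, and in every codimension for $n\leq 8$. This continues the smoothing theorem of Koll\'ar and Voisin, which requires $c>n/2$, far into the range where cycles cannot be smoothed. The proof is based on the behavior of Mather-Jacobian singularities under generic linkage.
\end{abstract}

\maketitle

\section{Introduction}

\noindent If two subvarieties $X$ and $Y$ of a nonsingular projective variety $A$ are linked, then $[X]+[Y]$ is the class of a complete intersection. Linkage is therefore a way of moving algebraic cycles. Hironaka \cite{Hir} used it for this purpose even before the foundations of the subject were laid by Peskine-Szpiro \cite{PS} and Huneke-Ulrich (\cite{HU85}, \cite{HU87}). His aim was the Chow group form of a question of Borel and Haefliger \cite{BH}: is $\CH_d(A)=\CH^c(A)$, where $c+d=n=\dim A$, generated by nonsingular subvarieties?

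Hironaka gave a positive answer for $d<c$ and $d\leq 3$. His method stops there because general links are singular in codimension four. By a different approach, Koll\'ar and Voisin \cite{KV} settled the whole range $d<c$. For $d\geq c$ the answer is negative in general. The first counterexample is due to Hartshorne-Rees-Thomas \cite{HRT}, and Benoist \cite{Ben} found counterexamples for all $d\geq c$ whenever $c+1$ has at least three ones in its binary expansion. In his examples with $d=c$, even local complete intersections do not generate the Chow group \cite{Bou}. So the problem becomes to decide which singularities have to be allowed. Kleiman's method \cite{Kle} shows that the singularities of Schubert varieties are enough after multiplication by $(c-1)!$. For integral cycles with $d\geq c\geq 3$, the method of \cite{KV} gives generators which cross themselves, and Benoist asks in his Bourbaki report \cite{Bou} whether one can at least use normal subvarieties.

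Meanwhile, the singularities created by linkage have become much better understood. Chardin and Ulrich \cite{CU} proved that a generic link of a local complete intersection with rational singularities again has rational singularities. Niu \cite{Niu} proved that Mather-Jacobian (MJ) canonical singularities, which are rational, pass to a generic link (see also \cite{IN}). His statement can be iterated, and this makes it possible to resume Hironaka's approach. For an integer $c\geq 3$, put
$$\rho(c)=\max\Big\{\,c+2,\ \big\lfloor \tfrac12\, c^{3/2}\big\rfloor\,\Big\}.$$

\begin{theorem}\label{mainthm}
Let $A$ be a nonsingular projective variety of dimension $c+d$ over an algebraically closed field of characteristic zero, and let $h$ be a hyperplane class. Assume that $c\geq 3$ and $1\leq d\leq \rho(c)$. Then every $\alpha\in \CH^c(A)$ can be written as
$$\alpha=[Y]-mh^c,$$
where $m$ is a positive integer and $Y\subset A$ is an irreducible subvariety with rational singularities. In particular, $Y$ is normal and Cohen-Macaulay.
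\end{theorem}

This is proved in Section 3 as a part of Theorem \ref{thm:main}. That theorem has no upper bound on $d$, and gives a variety $Y$ whose non-rational locus has codimension greater than $\rho(c)$ in $Y$. Since $mh^c$ is the class of a nonsingular complete intersection, we obtain the following consequence, where the cases $c\leq 2$ come from Kleiman's method.

\begin{corollary}\label{maincor}
Let $A$ be as above, of dimension $n$. The group $\CH^c(A)$ is generated by subvarieties with rational singularities in each of the following cases:
\begin{itemize}
\item[(1)] $c\geq (2n)^{2/3}$;
\item[(2)] $c\geq \frac n2-1$;
\item[(3)] $n\leq 8$.
\end{itemize}
The same holds for every $c$ after inverting the primes less than $(2n)^{2/3}$.
\end{corollary}

Thus Benoist's question has a positive answer, in a stronger form, for all but at most $(2n)^{2/3}$ of the Chow groups of an $n$-fold. We are not able to treat the remaining codimensions with integral coefficients. The difficulty is explained in Section 4, where the general case is stated as a conjecture.

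The proof does not use \cite{KV}. Following Hironaka, we resolve the cycle, embed it in $A\times\nP^r$ and link it many times. The result is an MJ-canonical variety $X$ with a finite morphism $f:X\to A$. For $d\geq c$ the image has multiple points, where it is not Cohen-Macaulay, and no link by a complete intersection in $A$ can repair this. The main idea is to link $X$ once more, inside a projective bundle over $A$, by equations that are \emph{linear} on the fibers. The projection of this last link then has no higher cohomology and has a normal image. However, linear equations cut out the larger scheme $\nP(f_*\sO_X)$, which contains the linear spans of the fibers of $f$. We show that Niu's theorem tolerates such an excess base locus if it carries no new log canonical center, and we verify this condition by counting jets.

\section{Mather-Jacobian singularities and envelopes}

\noindent The base field $k$ is algebraically closed of characteristic zero, and varieties are reduced and irreducible. For a coherent sheaf $M$ we write $\nP(M)=\Proj\Sym M$. A variety $Y$ has rational singularities if $R\nu_*\sO_{\widetilde Y}=\sO_Y$ for a resolution $\nu:\widetilde Y\to Y$.

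Let $Q$ be a nonsingular variety and let $E$ be a prime divisor on a nonsingular birational model $Q'\to Q$. For a nonzero ideal $\mathfrak a\subseteq\sO_Q$, the discrepancy of $E$ is
$$a(E;Q,\mathfrak a^N)=\ord_EK_{Q'/Q}-N\ord_E\mathfrak a.$$
MJ-canonical singularities are defined intrinsically, by comparing the Mather discrepancy with the Jacobian ideal (\cite{Ish}, \cite{dFD}, \cite{EIM}, \cite{EI}). We need only the following two facts about them, the first being a form of the Inversion of Adjunction.

\begin{theorem}[\cite{Ish}, \cite{dFD}, \cite{EIM}, \cite{EI}]\label{thm:MJ}
Let $X$ be a subvariety of codimension $N$ in a nonsingular variety $Q$.
\begin{itemize}
\item[(1)] $X$ is MJ-canonical if and only if $a(E;Q,I_X^N)\geq 0$ for every prime divisor $E$ over $Q$ whose center is a proper subset of $X$.
\item[(2)] If $X$ is MJ-canonical, then it has rational singularities.
\end{itemize}
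\end{theorem}

\begin{definition}\label{def:env}
Let $X$ be a reduced closed subscheme of pure codimension $N\geq 2$, possibly empty, in a nonsingular variety $Q$. A closed subscheme $W$ with $X\subseteq W\subsetneq Q$ is called an \emph{envelope} of $X$ if $W=X$ near the generic points of $X$, and $a(E;Q,I_W^N)\geq 0$ for every prime divisor $E$ over $Q$ whose center is not an irreducible component of $X$.
\end{definition}

\begin{remark}\label{rmk:env}
(1) A variety is its own envelope if and only if it is MJ-canonical. If $W$ is an envelope of $X$, then every component of $W$ not contained in $X$ has codimension greater than $N$, as one sees by blowing up its generic point.

(2) We use the following standard inequality. If the center of $E$ on a nonsingular variety $Q$ is defined at its generic point by regular parameters $z_1,\dots,z_j$, then
\begin{equation}\label{eq:coord}
a(E;Q,\sO_Q)+1\geq \ord_Ez_1+\dots+\ord_Ez_j.
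\end{equation}

(3) Suppose that $W=X$ near the generic points of $X$, and let $X^\circ$ be the dense open set of $X$ along which $W$ is nonsingular. Choose a log resolution $\mu:Q'\to Q$ of $I_W$ which, away from $W\setminus X^\circ$, is the blowup of $X^\circ$. We may assume that the closure $E_X$ of the exceptional divisor of this blowup is nonsingular. Write
$$I_W\cdot\sO_{Q'}=\sO_{Q'}(-D),\qquad K_{Q'/Q}-ND=G-E_X.$$
By (\ref{eq:coord}), $W$ is an envelope of $X$ if and only if $G$ is effective. It follows that envelopes are preserved under products with an affine space. By generic smoothness, they are also preserved under restriction to a general fiber of a smooth morphism $Q\to T$.
\end{remark}

Put $R_m=k[\tau]/(\tau^m)$. A \emph{jet of length $m$} on a scheme $W$ is a morphism $\Spec R_m\to W$. These jets form a scheme $J^m(W)$, which is the usual jet scheme of order $m-1$. The next statement is well known.

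\begin{proposition}\label{p:jets}
Let $W$ be a proper closed subscheme of a nonsingular variety $Q$.
\begin{itemize}
\item[(1)] If $W$ is an MJ-canonical variety, then $\dim J^m(W)\leq m\dim W$ for all $m\geq1$.
\item[(2)] Let $C\subseteq W$ be closed. Assume that, for all $m\geq 1$, the jets in $J^m(W)$ centered in $C$ form a set of dimension less than $m(\dim Q-N)$. Then $a(E;Q,I_W^N)\geq 0$ for every $E$ with center in $C$.
\end{itemize}
\end{proposition}

\begin{proof}
In (1), the pair $(Q,I_W^{\codim W})$ is log canonical, so the bound is Musta\c{t}\u{a}'s theorem \cite{Mus}. For (2), put $m=\ord_EI_W$. By \cite{ELM}, the divisor $E$ gives a cylinder of codimension $a(E;Q,\sO_Q)+1$ in the arc space of $Q$, consisting of arcs centered in $C$ along which $I_W$ has order at least $m$. By assumption this codimension is greater than $mN$.
\end{proof}

We now extend the main theorem of \cite{Niu}, which is the case $W=X$, to envelopes. The use of a log resolution in the proof follows that paper.

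\begin{proposition}\label{p:link}
Let $W$ be an envelope of $X$ in $Q$, where $X$ has codimension $N<\dim Q$. Let $L$ be a line bundle and let $\Sigma\subseteq H^0(Q,I_W\otimes L)$ be a finite dimensional space generating $I_W\otimes L$. Let $V$ be cut out by $N$ general elements of $\Sigma$, and let $Y$ be the closure of $V\setminus W$. Then $V$ is reduced of pure codimension $N$, we have $V=X\cup Y$, and $Y$ is its own envelope.
\end{proposition}

\begin{proof}
By Bertini's theorem, $V\setminus W$ is nonsingular of codimension $N$. Every component of $V$ has codimension at most $N$, so Remark \ref{rmk:env}(1) shows that $V$ has pure codimension $N$ and support $X\cup Y$. We use the notation of Remark \ref{rmk:env}(3). On $X^\circ$, the equations of $V$ give a map of rank $N$ vector bundles
$$u:\sO_{X^\circ}^{N}\longrightarrow (I_X/I_X^2)\otimes L|_{X^\circ}.$$
Since $\Sigma$ generates the target, $u$ has corank $j$ in codimension at least $j^2$. In particular, $V$ is generically reduced. Being a local complete intersection, it is reduced.

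The space $\Sigma$ defines a base point free system in $\mu^*L(-D)$. Therefore
$$I_V\cdot \sO_{Q'}=I_{\widetilde Y}\cdot\sO_{Q'}(-D),$$
where $\widetilde Y$ is nonsingular of codimension $N$ and transversal to $E_X$. Moreover, no component of $\widetilde Y$ lies in $D$, and no component of $\widetilde Y\cap E_X$ lies over $W\setminus X^\circ$. In particular, $\mu(\widetilde Y)=Y$.

Let $E$ be a prime divisor with $a(E;Q,I_Y^N)<0$. As $I_V\subseteq I_Y$ and $G\geq 0$, we have
$$0>a(E;Q,I_V^N)\geq a(E;Q',I_{E_X}\cdot I_{\widetilde Y}^N).$$
By (\ref{eq:coord}), the center of $E$ on $Q'$ is a component of $E_X$, of $\widetilde Y\cap E_X$, or of $\widetilde Y$. We must exclude the first two cases. The first is impossible because no component of $X$ lies in $Y$.

In the second case, note that $\widetilde Y\cap E_X$ has pure dimension $\dim X-1$ and coincides with $\nP(\coker u)$ over $X^\circ$. The part over the points of corank $j\geq2$ has dimension at most $\dim X-j^2+j-1<\dim X-1$. Hence the center of $E$ on $Q$ contains a point $x\in X^\circ$ of corank one. The fiber of the proper morphism $\widetilde Y\to Q$ over $x$ is a reduced point, so this morphism is a closed embedding over a neighborhood of $x$. Thus $Y$ is nonsingular at $x$, and it is its own envelope near $x$. Since the center of $E$ has dimension less than $\dim Y$, this is a contradiction.
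\end{proof}

The next proposition turns a finite morphism into a subvariety with rational singularities. It can be viewed as a link of modules (cf. \cite{Nag}) by a determinantal scheme. Pushing forward a Koszul complex from a projective bundle is Kempf's technique \cite{Kem}.

\begin{proposition}\label{p:det}
Let $A$ be a nonsingular quasi-projective variety of dimension $c+d$, with $c\geq2$ and $d\geq1$. Let $H$ be a very ample line bundle with class $h$, let $M$ be a quotient of $\sO_A^q$, and let $\pi:Q=A\times\nP^{q-1}\to A$ be the projection. Assume that $W=\nP(M)\subset Q$ is an envelope of a scheme $X$ of pure dimension $d$ which is finite over $A$. Then for every $j\gg0$ there is a subvariety $Y\subset A$ with rational singularities such that
$$[Y]+\pi_*[X]=\binom{q+c-1}{c}j^ch^c\quad\text{in }\CH^c(A).$$
\end{proposition}

\begin{proof}
The codimension of $X$ in $Q$ is $N=q+c-1$. Since $\dim W\leq d$, the open set $U=A\setminus\Supp M$ is dense. Let $K$ be the kernel of $\sO^q_A\to M$. Take $j$ so large that $K\otimes H^{j-1}$ is generated by finitely many sections. Let $\Sigma$ be spanned by their products with finitely many sections of $H$ that embed $A$. Viewed as linear forms on the fibers of $\pi$, the elements of $\Sigma$ generate $I_W\otimes L$, where $L=H^j\boxtimes\sO(1)$, and they embed $\pi^{-1}(U)$ in a projective space.

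Let $V=X\cup Y'$ be given by Proposition \ref{p:link}. As $\dim Q>N$, Bertini's theorem shows that $V\setminus W$ is irreducible and meets $\pi^{-1}(U)$. Hence $Y'$ is an MJ-canonical variety, and so it has rational singularities. Put $Y=\pi(Y')$.

Over $U$, the scheme $V$ is the projectivized cokernel of a general $q\times N$ matrix. The cokernel has rank $i$ in codimension at least $i(i+c-1)$, so the corresponding part of $V$ has dimension at most $d-(i-1)(i-1+c)$. Thus the rank is one at the generic point of $Y$, and $Y'\to Y$ is birational. The formula for $[Y]$ now follows by pushing forward $[V]=c_1(L)^N$.

The sheaf $\sO_V$ is resolved by the Koszul complex, whose term in degree $-i$ is a direct sum of copies of $L^{-i}$. For $i>0$, the sheaf $R^p\pi_*L^{-i}$ vanishes unless $p=q-1$ and $i\geq q$, and then $p-i<0$. So the only term of nonnegative total degree in the hypercohomology spectral sequence is $\pi_*\sO_Q=\sO_A$. It follows that $\sO_A\to\pi_*\sO_V$ is surjective and that $R^p\pi_*\sO_V=0$ for $p>0$.

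The kernel of $\sO_V\to\sO_{Y'}$ is supported on $X$, which is finite over $A$, so it has no higher direct images. Hence $\sO_A\to\pi_*\sO_{Y'}$ is surjective and $R^p\pi_*\sO_{Y'}=0$ for $p>0$. In other words, $R\pi_*\sO_{Y'}=\sO_Y$. Composing with a resolution of $Y'$, we conclude that $Y$ has rational singularities.
\end{proof}

\section{Generic linkage of cycles}

\noindent In this section we move a cycle until Proposition \ref{p:det} applies to it. All links are first made generically, by adjoining variables as in \cite{HU85} and \cite{HU87}. The variables are replaced by general forms only at the end.

\begin{definition}\label{def:tower}
Let $P$ be a nonsingular projective variety with a very ample line bundle $\sO(1)$ of class $\eta$. Let $X_0\subset P$ be a nonempty nonsingular closed subscheme of pure codimension $N\geq2$, and fix an integer $g\geq1$. Starting with $P_0=P$, we define varieties $P_i$, each the total space of a direct sum of copies of $\sO(g)$ over $P$, and subschemes $X_i\subset P_i$.

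Since $P_i$ is affine over $P$, some twist $I_{X_i}(v)$ is generated by global sections $f_1,\dots,f_t$. Let $P_{i+1}$ be the total space of $\sO(g)^{Nt}$ over $P_i$, with tautological sections $U_{jl}$ of $\sO(g)$. Let $V_{i+1}\subset P_{i+1}$ be defined by the sections
$$\alpha_j=U_{j1}f_1+\dots+U_{jt}f_t,\qquad 1\leq j\leq N,$$
of $\sO(v+g)$. The subscheme $X_{i+1}$ is defined by $(I_{V_{i+1}}:I_{X_i}\sO_{P_{i+1}})$. We call $X_i$ the \emph{$i$-th generic link} of $X_0$. We denote by $\Gamma_i\subseteq X_i$ the closed set of points whose image in $P_l$ lies in $X_l$ for all $0\leq l\leq i$.
\end{definition}

\begin{remark}\label{rmk:tower}
(1) Locally over $P_i$, this is the usual generic link. The scheme $V_{i+1}$ is reduced of codimension $N$, and it is the union of $X_{i+1}$ and the preimage of $X_i$ (\cite{HU85}). The scheme $X_{i+1}$ is a variety, being the closure of a vector bundle over $P_i\setminus X_i$. Identifying $\CH^N(P_i)$ with $\CH^N(P)$, we get
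\begin{equation}\label{eq:class}
[X_i]\equiv(-1)^i[X_0]\pmod{\nZ\eta^N}.
\end{equation}

(2) By \cite[Theorem 1.1]{Niu}, a generic link of an MJ-canonical subvariety of a nonsingular affine variety is MJ-canonical. Hence every $X_i$ with $i\geq1$ is MJ-canonical, and in particular Cohen-Macaulay.
\end{remark}

We first show that $\Gamma_i$ becomes negligible. The argument, which runs a chain of links backwards, is taken from Benoist \cite[Section 1]{Ben}.

\begin{proposition}\label{p:gamma}
If $\Gamma_i$ is nonempty, then $\codim_{P_{2i+1}}\Gamma_{2i+1}>\codim_{P_i}\Gamma_i$. Consequently, the codimension of $\Gamma_i$ tends to infinity with $i$.
\end{proposition}

\begin{proof}
For $j\geq i$, the set $\Gamma_j$ lies in the preimage of $\Gamma_i$. So it is enough to show that, for every closed point $y\in\Gamma_i$, the fiber of $P_{2i+1}$ over $y$ is not contained in $X_{2i+1}$. Put $\sO=\sO_{P_i,y}$, put $J_l=I_{X_l}\sO$ for $0\leq l\leq i$, and put $J_{-1}=\sO$. For $0\leq l\leq i$ there is a regular sequence $\beta_l$ of length $N$ in $J_l$ with $((\beta_l):J_l)=J_{l-1}$. Indeed, we can take the equations of $V_l$ if $l\geq1$, and those of $X_0$ if $l=0$.

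For $0\leq l\leq i+1$, we construct a morphism $\sigma_l:\Spec\sO\to P_{i+l}$ over $P_i$ which pulls $I_{X_{i+l}}$ back to $J_{i-l}$. The case $l=0$ is clear. Given $\sigma_l$ with $l\leq i$, the chosen generators of $I_{X_{i+l}}$ pull back to generators of $J_{i-l}$. Expressing $\beta_{i-l}$ in terms of them assigns values to the new variables. This defines a lift $\sigma_{l+1}$ which pulls the equations $\alpha$ of $V_{i+l+1}$ back to $\beta_{i-l}$.

Let $R$ be the local ring of $P_{i+l+1}$ at $\sigma_{l+1}(y)$ and let $I=I_{X_{i+l}}R$. The kernel of $R\to\sO$ is generated by a regular sequence, which is also regular on $R/(\alpha)$. Now $R/I$ is a maximal Cohen-Macaulay module over the Gorenstein ring $R/(\alpha)$. Therefore the formation of
$$((\alpha):I)/(\alpha)=\Hom(R/I,R/(\alpha))$$
commutes with reduction modulo this sequence. Thus $I_{X_{i+l+1}}$ pulls back to $J_{i-l-1}$. At the last step we obtain $\sigma_{i+1}(y)\notin X_{2i+1}$.
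\end{proof}

Next we measure how far $X_i$ is from being smooth over $P$. For a closed point $y\in X_i$, define its \emph{defect} by
$$\epsilon(y)=N-\dim_k\operatorname{Im}\big(I_{X_i,y}\xrightarrow{\ d\ }\Omega_{P_i/P}\otimes k(y)\big).$$
This is a nonnegative upper semicontinuous function on $X_i$. Put
$$\kappa(0)=0,\qquad \kappa(e)=\max\Big\{4,\binom{e+1}{2}\Big\}\quad\text{for }e\geq1.$$

\begin{proposition}\label{p:defect}
Let $p\in P$ be a closed point and let $e\geq0$. In the fiber of $P_i$ over $p$, the points of $X_i\setminus\Gamma_i$ of defect at least $e$ form a set of codimension at least $N+\kappa(e)$.
\end{proposition}

\begin{proof}
The set is empty if $i=0$ or $e>N$. We assume $e\leq N$ and pass from $i$ to $i+1$. Let $y'\in X_{i+1}\setminus\Gamma_{i+1}$ be a point over $p$, with image $y\in P_i$. All differentials below are taken relative to $P$.

If $y\notin X_i$, then $\alpha_1,\dots,\alpha_N$ are independent linear forms on the fiber over $y$. Such points $y'$ have defect zero and form a set of codimension $N$.

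Otherwise $y\in X_i\setminus\Gamma_i$. Fix the value $e_0=\epsilon(y)$. By induction, $y$ moves in a set of codimension at least $N+\kappa(e_0)$, so we may assume $e>e_0$. At $y'$ we have $d\alpha_j=\sum_l U_{jl}\,df_l$. As $(U_{jl})$ varies, these are $N$ arbitrary vectors in a space of dimension $N-e_0$. If $\epsilon(y')\geq e$, they span a space of dimension at most $N-e$. This is a condition of codimension $e(e-e_0)$ on $(U_{jl})$. Since
$$\kappa(e_0)+e(e-e_0)\geq\kappa(e)\qquad\text{unless }(e_0,e)=(0,1),$$
only the case $e_0=0$, $e=1$ remains.

In this case we may assume that $f_1,\dots,f_N$ generate $I_{X_i}$ near $y$. After a linear change of the variables over $\sO_{P_i,y}$, we have $\alpha_j=\sum_{l\leq N}U_{jl}f_l$. By Cramer's rule, $\Delta=\det(U_{jl})_{j,l\leq N}$ belongs to $I_{X_{i+1}}$. Suppose that this square matrix has rank $N-1$ at $y'$. Then $d\Delta$ involves the $dU_{jl}$ while the $d\alpha_j$ do not, and hence $\epsilon(y')=0$. So a positive defect forces the rank to be at most $N-2$, which is a condition of codimension $4$.
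\end{proof}

Let $w$ be the rank of the vector bundle $P_i$ over $P$. If $S$ is a finite scheme of length $\ell(S)$ with a morphism to $P$, then its lifts $S\to P_i$ form the vector space $H^0(S,\sO(g))^w$ of dimension $w\ell(S)$.

\begin{corollary}\label{p:lift}
Let $S'$ be a closed subscheme of $S$, possibly empty, and fix a lift of $S'$. Consider the lifts $S\to X_i\setminus\Gamma_i$ which extend it and meet only points of defect at most $e$. They form a set of dimension at most
$$(w-N+e)\big(\ell(S)-\ell(S')\big).$$
\end{corollary}

\begin{proof}
By induction, we may assume $\ell(S)=\ell(S')+1$. If $S$ is the disjoint union of $S'$ and a point, we apply Proposition \ref{p:defect} with defect bound zero. Otherwise $S$ is a square zero extension of $S'$ at one point, with image $y\in X_i$. Near $y$, the scheme $X_i$ lies in a subscheme of $P_i$ which is smooth over $P$ of relative dimension $w-N+\epsilon(y)$. The extensions with values in this subscheme form an affine space of that dimension.
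\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $A$ be a nonsingular projective variety of dimension $n=c+d$, with $c\geq3$ and $d\geq1$. Let $H$ be a very ample line bundle with class $h$. For every $\alpha\in\CH^c(A)$ there are a subvariety $Y\subset A$ and an integer $m>0$ such that $\alpha=[Y]-mh^c$ and $Y$ has rational singularities outside a closed set of codimension greater than $\rho(c)$ in $Y$. This set is empty if $d\leq\rho(c)$.
\end{theorem}

\begin{proof}
Write $\rho=\rho(c)$. Note that $\rho=c+2$ for $c\leq7$, and $\rho\leq\frac12c^{3/2}$ for $c\geq 8$. We fix the integers
$$(g,e)=\begin{cases}(2,0)&\text{if }c\leq7,\\[2pt] \big(\lceil\sqrt{c/2}\,\rceil,\ \lfloor c/2\rfloor-1\big)&\text{if }c\geq8.\end{cases}$$
They will bound the lengths and the defects of the fibers of the moved cycle.

Every subvariety of $A$ is a component of a complete intersection. Hence $\alpha$ is congruent modulo $\nZ h^c$ to a nonempty sum of classes of subvarieties, with repetitions allowed. Embed the disjoint union of projective resolutions of these subvarieties in some $\nP^r$. This gives a nonsingular subscheme
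$$X_0\subset P=A\times\nP^r$$
of pure codimension $N=c+r$, whose pushforward to $A$ is congruent to $\alpha$. Apply Definition \ref{def:tower} with $\sO(1)=H\boxtimes\sO_{\nP^r}(1)$ and the above $g$. By Proposition \ref{p:gamma}, we can fix an odd $s$ such that $\codim\Gamma_s>\dim P$. Let $w$ be the rank of $P_s$, so that $\dim X_s=d+w$.

Let $T=H^0(P,\sO(g))^w$ be the space of sections of $P_s\to P$. The evaluation map $P\times T\to P_s$ is a surjection of vector bundles. So the preimage $\sX\subset P\times T$ of $X_s$ is an MJ-canonical variety. Since $\codim\Gamma_s>\dim P$, the sections avoiding $\Gamma_s$ form a dense open set $T^\circ\subseteq T$. We restrict $\sX$ to $T^\circ$, put $B=A\times T^\circ$, and consider the projection
$$f:\sX\subset B\times\nP^r\longrightarrow B.$$
Here $\dim\sX=\dim B-c$. Because $\sO(1)$ is very ample, the restriction map
\begin{equation}\label{eq:sep}
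T\longrightarrow H^0(S,\sO(g))^w
\end{equation}
is surjective for every subscheme $S\subset P$ of length at most $g+1$.

Let $B^\circ\subseteq B$ be the set of points over which the fiber of $f$ has the following two properties:
\begin{itemize}
\item[(i)] it is finite of length at most $g$;
\item[(ii)] if its length is at least two, then each of its points maps to a point of $X_s$ of defect at most $e$.
\end{itemize}
This set is open, by semicontinuity and the properness of $f$.

\begin{claim}\label{clm:fibers}
The complement of $B^\circ$ has codimension greater than $c+\rho$ in $B$.
\end{claim}

\noindent\textit{Proof of Claim \ref{clm:fibers}.} We count finite schemes by their structure constants, as in \cite{Poo}. A local $k$-algebra of length $b$ has a basis $1,z_1,\dots,z_{b-1}$ such that each span $\langle z_j,\dots,z_{b-1}\rangle$ is an ideal. Then $z_iz_j\in\langle z_{j+1},\dots,z_{b-1}\rangle$ for $i\leq j$, so the multiplication depends on at most $\sum_jj(b-1-j)=\binom b3$ parameters. An embedding in a chart $\nA^r$ is given by $r$ generators of the algebra. The triangular changes of basis form a group of dimension $\binom b2$, which acts freely on these data. Hence the local subschemes of length $b$ in $\nP^r$ form a family of dimension at most $rb+\binom b3-\binom b2$.

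Fix $x\in A$ and such a subscheme $S\subset\{x\}\times\nP^r$. Consider the lifts $S\to X_s\setminus\Gamma_s$ centered at a point of defect $\epsilon$. By Proposition \ref{p:defect} and Corollary \ref{p:lift}, they have codimension at least $Nb+\kappa(\epsilon)-\epsilon(b-1)$ in $H^0(S,\sO(g))^w$. Subtracting the number of parameters for $S$ leaves
$$\phi(b,\epsilon)=cb-\binom b3+\binom b2+\kappa(\epsilon)-\epsilon(b-1).$$
Now consider the points of $B$ whose fiber contains disjoint local subschemes of lengths $b_j$, centered at points of defects $\epsilon_j$, where $\sum b_j\leq g+1$. By (\ref{eq:sep}), they form a set of codimension at least $\sum_j\phi(b_j,\epsilon_j)$. The identity
$$\binom b2+\binom{\epsilon+1}2-\epsilon(b-1)=\frac{(\epsilon-b+1)(\epsilon-b+2)}2+b-1$$
shows that
\begin{equation}\label{eq:phi}
\phi(b,\epsilon)\geq cb-\binom b3+b-1.
\end{equation}

A fiber violating (i) contains a subscheme of length $g+1$. If $c\leq7$, then $g+1=3$, and (\ref{eq:phi}) gives codimension at least $3c>2c+2=c+\rho$. If $c\geq8$, then $\sqrt{c/2}\leq g\leq\frac32\sqrt{c/2}$, and (\ref{eq:phi}) gives codimension at least
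$$c(g+1)-\binom{g+1}3=c+g\Big(c-\frac{g^2-1}6\Big)\geq c+\frac{3}{4\sqrt2}\,c^{3/2}>c+\rho.$$

A fiber violating (ii) contains a subscheme of length two through a point of defect $\epsilon\geq e+1$. We have $\phi(1,\epsilon)=c+\kappa(\epsilon)$ and $\phi(2,\epsilon)=2c+1+\kappa(\epsilon)-\epsilon$. So, whether the subscheme is reduced or not, the codimension is at least
$$2c+1+\kappa(\epsilon)-\epsilon\geq 2c+1+\max\Big\{2,\binom{e+1}2\Big\}.$$
For $c\leq7$ the right side is $2c+3>c+\rho$. For $c\geq8$ we have $e\geq(c-3)/2$, so the right side exceeds $c+\rho$ by at least
$$c+1+\frac{(c-1)(c-3)}8-\frac{c^{3/2}}2=\frac{c(\sqrt c-2)^2+11}8>0.$$
Claim \ref{clm:fibers} follows.

\medskip
Let $\sX^\circ=f^{-1}(B^\circ)$, which is finite over $B^\circ$. Put
$$\sM=f_*\sO_{\sX^\circ},\qquad W=\nP(\sM).$$
The surjection $f^*\sM\to\sO_{\sX^\circ}$ embeds $\sX^\circ$ in $W$ as a closed subscheme. Let $B_2\subset B^\circ$ be the closed set where the fiber of $f$ has length at least two, and let $C\subseteq W$ be its preimage. Away from $B_2$ the map $\sO_{B^\circ}\to\sM$ is surjective, so $W=\sX^\circ$ away from $C$. The following estimate is the heart of the proof. (Jets are applied to determinantal singularities in a different setting in \cite{BM}.)

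\begin{claim}\label{clm:jets}
For every $m\geq1$, the jets in $J^m(W)$ centered in $C$ form a set of dimension less than $m\dim\sX$.
\end{claim}

\noindent\textit{Proof of Claim \ref{clm:jets}.} Write $R=R_m$. For $\gamma\in J^m(B^\circ)$, put
$$S_\gamma=\sX\times_B\Spec R\subset\nP^r_R,$$
so that $\gamma^*\sM=\sO_{S_\gamma}$. A jet of $W$ over $\gamma$ is a surjection of $R$-modules $\sO_{S_\gamma}\to R$, up to a unit of $R$. If such a jet exists and is centered in $C$, then as an $R$-module
$$\sO_{S_\gamma}\cong\Lambda=\bigoplus_{i=1}^b(R/\tau^{\lambda_i})v_i,\qquad m=\lambda_1\geq\dots\geq\lambda_b\geq1,\quad 2\leq b\leq g.$$
Fix the partition $\lambda$ and an affine chart $\nA^r\subset\nP^r$. Let $Z$ be the constructible set of those $\gamma$ for which $S_\gamma$ has type $\lambda$ and lies in the chart. Finitely many such sets contain all the jets $\gamma$ in question. Put
$$\ell=\sum_i\lambda_i,\qquad m'=m-\lambda_2,\qquad b_j=\#\{i\mid\lambda_i\geq j\}.$$
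Then $2\leq b_j\leq g$ for $1\leq j\leq\lambda_2$, and $b_j=1$ for $\lambda_2<j\leq m$. In the rest of the proof of the claim, $\sum_j$ denotes a sum over $1\leq j\leq\lambda_2$. Thus $\ell-m'=\sum_jb_j$. Since $\dim_k\Hom_R(\Lambda,R)=\ell$, the jets of $W$ over a given $\gamma\in Z$ form a set of dimension
\begin{equation}\label{eq:over}
\ell-m=\sum\nolimits_j(b_j-1).
\end{equation}

To bound $\dim Z$, consider the constructible set $\widetilde Z$ of triples $(\theta,u,\gamma)$ of the following kind: $\theta$ is a commutative $R$-algebra structure on $\Lambda$ with unit $v_1$, the jet $\gamma$ lies in $Z$, and $u\in\Lambda^r$ defines an isomorphism from $\Spec(\Lambda,\theta)$ onto $S_\gamma\subset\nA^r_R$.

For $\gamma\in Z$, the unit of $\sO_{S_\gamma}$ generates a free submodule. It is a direct summand because $R$ is self-injective. Hence there is a module isomorphism $\sO_{S_\gamma}\to\Lambda$ taking $1$ to $v_1$, and these isomorphisms correspond bijectively to the points of $\widetilde Z$ over $\gamma$. They form a torsor under the automorphisms of $\Lambda$ fixing $v_1$. So the fibers of $\widetilde Z\to Z$ have dimension
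\begin{equation}\label{eq:aut}
\sum_{i\geq2}\sum_{l\geq1}\min(\lambda_i,\lambda_l)=\sum\nolimits_jb_j(b_j-1).
\end{equation}
The structure $\theta$ is determined by the products $v_{i'}v_i$ with $2\leq i'\leq i$, and such a product is killed by $\tau^{\lambda_i}$. Therefore $\theta$ moves in a set of dimension at most
\begin{equation}\label{eq:mult}
\sum_{2\leq i'\leq i}\ \sum_{l\geq1}\min(\lambda_i,\lambda_l)=\sum\nolimits_jb_j\binom{b_j}2.
\end{equation}

Now fix $\theta$ and put $S=\Spec(\Lambda,\theta)$. The annihilator of $\tau^{\lambda_2}$ in $\Lambda$ is an ideal with quotient $R/\tau^{m'}$. It defines a closed subscheme $S'\cong\Spec R_{m'}$ of $S$, which is empty if $m'=0$. Write $\gamma=(\gamma_A,\sigma)$, with $\gamma_A\in J^m(A)$ and $\sigma\in T\otimes_kR$. The pair $(\gamma_A,u)$ gives a morphism $S\to P$, and $\sigma$ gives a lift $\psi:S\to X_s\setminus\Gamma_s$. By (ii), this lift meets only points of defect at most $e$. We count the possible $(u,\gamma_A,\sigma)$ in four steps.
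\begin{itemize}
\item[(a)] The restriction $\psi|_{S'}$ is a jet of length $m'$ on the MJ-canonical variety $X_s$. By Proposition \ref{p:jets}(1), it depends on at most $m'(d+w)$ parameters.
\item[(b)] This restriction determines $\gamma_A$ modulo $\tau^{m'}$ and also $u|_{S'}$. Extending them to $(\gamma_A,u)$ takes at most $n\lambda_2+r(\ell-m')$ parameters.
\item[(c)] By Corollary \ref{p:lift}, the extension $\psi$ then depends on at most $(w-N+e)(\ell-m')$ parameters.
\item[(d)] The $R$-linear map $T\otimes_kR\to H^0(S,\sO(g))^w$ is surjective, by (\ref{eq:sep}) for the closed fiber of $S$ and Nakayama's lemma. So the $\sigma$ which induce $\psi$ depend on $m\dim T-w\ell$ parameters.
\end{itemize}
The sum of these four numbers is $m\dim B-cm'-(c-e)(\ell-m')$. Add (\ref{eq:mult}), subtract (\ref{eq:aut}), and add (\ref{eq:over}). We find that the jets of $W$ over $Z$ form a set of dimension at most
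\begin{equation}\label{eq:total}
m(\dim B-c)-\sum\nolimits_j\chi(b_j),
\end{equation}
where
$$\chi(b)=(c-1)(b-1)-eb-\tfrac12\,b(b-1)(b-2).$$

Since $\lambda_2\geq1$, it remains to check that $\chi(b)>0$ for $2\leq b\leq g$. We have $\chi(2)=c-1-2e>0$. If $3\leq b\leq g$, then $c\geq8$ and $b(b-2)<(g-1)^2<c/2$. Therefore
$$\frac{\chi(b)}{b-1}\geq c-1-\frac32e-\frac{b(b-2)}2>c-1-\frac34(c-2)-\frac c4>0.$$
This proves Claim \ref{clm:jets}.

\medskip
The pullback of $H$ to $B^\circ$ is ample. After twisting $\sM$, which does not change $W$, we may therefore choose a surjection $\sO^q_{B^\circ}\to\sM$. It embeds $W$ in $B^\circ\times\nP^{q-1}$. The case $m=1$ of Claim \ref{clm:jets} shows that $C$ does not contain $\sX^\circ$. Away from $C$, the scheme $W$ coincides with the MJ-canonical variety $\sX^\circ$. Along $C$ we apply Claim \ref{clm:jets} and Proposition \ref{p:jets}(2). We conclude that $W$ is an envelope of $\sX^\circ$.

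Take a general $\sigma\in T^\circ$ and put $A^\circ=\{x\in A\mid(x,\sigma)\in B^\circ\}$. By Claim \ref{clm:fibers}, the complement of $A^\circ$ has codimension greater than $c+\rho$ in $A$. In particular, $\CH^c(A^\circ)=\CH^c(A)$. By Remark \ref{rmk:env}(3), the fiber $W_\sigma=\nP(\sM|_{A^\circ})$ is an envelope of $X=\sX^\circ_\sigma$, which has pure dimension $d$ and is finite over $A^\circ$.

The class of the general fiber $\sX_\sigma$ in $\CH^N(P)$ is $\sigma^*[X_s]$. Since $s$ is odd and $\eta^N$ pushes forward to $\binom Nrh^c$, the congruence (\ref{eq:class}) shows that the pushforward of $[X]$ is $-\alpha+m_0h^c$ for some $m_0\in\nZ$. Proposition \ref{p:det} now gives a subvariety $Y^\circ\subset A^\circ$ with rational singularities and with class
$$[Y^\circ]=\alpha+\Big(\binom{q+c-1}cj^c-m_0\Big)h^c.$$
For $j\gg0$ the coefficient of $h^c$ is positive. The closure $Y$ of $Y^\circ$ in $A$ has all the required properties.
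\end{proof}

\section{Variants and conjectures}

\noindent To deduce Corollary \ref{maincor}, we combine Theorem \ref{mainthm} with the following known consequence of Kleiman's method \cite{Kle}.

\begin{proposition}\label{p:kleiman}
Let $A$ be a nonsingular projective variety, let $c\geq1$, and let $\alpha\in\CH^c(A)$. Then $(c-1)!\,\alpha$ is an integral combination of classes of subvarieties with rational singularities.
\end{proposition}

\begin{proof}
For a subvariety $Z$ of codimension $c$ one has $c_c(\sO_Z)=\pm(c-1)!\,[Z]$ by \cite[Example 15.3.1]{Ful}. Taking locally free resolutions and twisting, we write $(c-1)!\,\alpha$ as an integral polynomial in the Chern classes of globally generated vector bundles. So it is pulled back from a product $\mathbb G$ of Grassmannians. The Chow group of $\mathbb G$ is generated by Schubert varieties, which have rational singularities \cite{Ram}. Let $G$ be the product of general linear groups acting on $\mathbb G$. The morphism $G\times A\to\mathbb G$ is smooth. Hence the preimage of a Schubert variety has rational singularities, and so does its general fiber over $G$. That fiber represents the pullback of the Schubert class.
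\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
The cases $c=0$ and $c=n$ are trivial, and the cases $c=1,2$ follow from Proposition \ref{p:kleiman}. Let $3\leq c<n$ and $d=n-c$. Condition (1) gives $d\leq n\leq\frac12c^{3/2}$, while each of (2) and (3) gives $d\leq c+2$. So Theorem \ref{mainthm} applies. For the last assertion, use Proposition \ref{p:kleiman} when $c<(2n)^{2/3}$.
\end{proof}

The following example shows what the last link does at the double points that occur in the middle dimension.

\begin{example}\label{ex:planes}
Let $A=\nA^{2c}$ with coordinates $x_1,\dots,x_c,y_1,\dots,y_c$, where $c\geq3$. Let $X$ be the disjoint union of the linear spaces $\{x=0\}$ and $\{y=0\}$. Its image in $A$ is not Cohen-Macaulay, and by \cite{PS} neither is any link of the image. Take $M=\sO_A/(x)\oplus\sO_A/(y)$. Then $W\subset A\times\nP^1$ is defined by the forms $x_iu$ and $y_iv$. It consists of $X$ and the line joining the two points over the origin. The $c+1$ forms
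$$x_1u+y_1v,\ \dots,\ x_{c-1}u+y_{c-1}v,\quad x_cu,\quad y_cv$$
link $X$ to a nonsingular variety $Y'$. Its image $Y$ is defined by
$$x_c=y_c=0,\qquad \operatorname{rank}\begin{pmatrix}x_1&\cdots&x_{c-1}\\ y_1&\cdots&y_{c-1}\end{pmatrix}\leq1.$$
Thus the double point is replaced by the cone over $\nP^1\times\nP^{c-2}$. This is a rational singularity, and for $c\geq4$ it is not a complete intersection. By the examples in \cite{Bou}, singularities that are not complete intersections cannot always be avoided in Theorem \ref{mainthm}, already for $c=d=6$.
\end{example}

\begin{remark}\label{rmk:limit}
The constant $\frac12$ in $\rho(c)$ has not been optimized, but some bound on $d$ seems to be inherent in our method. If $\nP(f_*\sO_X)$ is an envelope of $X$, then it has dimension at most $d$, so every fiber of $f$ has length at most $d+1$. On the other hand, by examples of Lazarsfeld and Beheshti-Eisenbud \cite{BE}, the general projection of a nonsingular $d$-fold onto a hypersurface can have fibers of length exponential in $\sqrt d$. We expect the same behavior for any fixed $c$. If so, cycles with $d$ very large compared to $c$ have to be moved in a way that is not generic.
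\end{remark}

In view of Corollary \ref{maincor} and Proposition \ref{p:kleiman}, we nevertheless expect that no bound is needed.

\begin{conjecture}
All Chow groups of a nonsingular projective variety in characteristic zero are generated by subvarieties with rational singularities.
\end{conjecture}

The first case not covered here is that of cycles of codimension three on a variety of dimension nine. In this case Theorem \ref{thm:main} gives generators with at most finitely many non-rational points.

\end{document}
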